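\documentclass[10pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\N{\mathbb N}\def\E{\mathbb E}
\def\ep{\varepsilon}\def\bl{\boldsymbol\lambda}\def\tw{\widetilde\omega}
\def\cP{\mathcal P}\def\cQ{\mathcal Q}\def\cM{\mathcal M}\def\cN{\mathcal N}
\def\cR{\mathcal R}\def\cS{\mathcal S}\def\cL{\mathcal L}\def\cH{\mathcal H}\def\cY{\mathcal Y}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Regularity of all optimal spectral partitions]{Regularity of all optimal partitions for monotone functions of Laplacian eigenvalues}
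\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega\subset\R^N$ be a bounded domain. We consider partitions of $\Omega$ that minimize a monotone function of finitely many Dirichlet eigenvalues of the cells, such as $\sum_i\lambda_{k_i}(\omega_i)$ or $\max_i\lambda_{k_i}(\omega_i)$. For smooth, strictly increasing costs, Ramos, Tavares and Terracini found one minimizer whose interface is $C^{1,\alpha}$ outside a set of dimension $N-2$. We prove that every minimizer is regular, once a part of the nodal set of its eigenfunctions is filled in. The cost is only required to decrease strictly when all the eigenvalues do. The interface is real analytic outside a closed $(N-2)$--rectifiable set of locally finite Minkowski content. We also describe the singular points in the plane, and the triple junctions in every dimension.
\end{abstract}

\maketitle

\section{Introduction}

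Let $\Omega\subset\R^N$, $N\ge2$, be a bounded connected open set and let $m\ge2$. For $i=1,\dots,m$ fix a finite nonempty set $J_i\subset\N$, and put $k_i=\max J_i$. This paper deals with the problem
\begin{equation}\label{eq:P}
\inf_{\omega\in\cP_m(\Omega)}F(\bl(\omega)),\qquad
\bl(\omega)=\big(\lambda_j(\omega_i)\big)_{1\le i\le m,\ j\in J_i}.
\end{equation}
Here $\cP_m(\Omega)$ is the class of $m$--tuples $\omega=(\omega_1,\dots,\omega_m)$ of disjoint nonempty open subsets of $\Omega$, the $\lambda_j$ are the Dirichlet eigenvalues of $-\Delta$ repeated according to multiplicity, and $F$ is a real function, nondecreasing in each variable. The natural class for existence \cite{BBH} is the larger class $\cQ_m(\Omega)$, whose cells are quasi-open sets of positive measure.

For first eigenvalues the theory is well developed. Regularity of the interface goes back to \cite{CTV,CL1,CL2,HHT1,TT}. Alper \cite{Al} proved that the singular set is rectifiable and has locally finite measure. Ognibene and Velichkov \cite{OV} described the triple junctions, and further results on junctions are due to De Silva, Savin and Shahgholian \cite{DSS1,DSS2}. Higher eigenvalues are harder, since they may be multiple and their eigenfunctions change sign. The basic result is the following.

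\begin{theorem}[Ramos, Tavares, Terracini \cite{RTT}]\label{thm:RTT}
Let $J_i=\{k_i\}$. Assume that $F$ is $C^1$, has positive partial derivatives, and diverges with each variable. Then \eqref{eq:P} has a solution whose interface is a $C^{1,\alpha}$ hypersurface outside a closed set of Hausdorff dimension at most $N-2$. Along this hypersurface, suitable Lipschitz eigenfunctions satisfy the reflection law \eqref{eq:refl} below.
\end{theorem}

Whether \emph{every} solution has a regular representative was asked in \cite[Section 2]{RTT}, where the cost $\max_i\lambda_{k_i}(\omega_i)$ was also proposed. Tavares and Zilio \cite{TZ} proved the same regularity for all minimizers of smooth costs that are symmetric and strictly increasing in \emph{all} of $\lambda_1(\omega_i),\dots,\lambda_{k_i}(\omega_i)$. This excludes both $\sum_i\lambda_{k_i}(\omega_i)$ and $\max_i\lambda_{k_i}(\omega_i)$ as soon as some $k_i>1$. (For a single set under a volume penalization, such degenerate costs are treated in \cite{KL}.) To our knowledge, $C^{1,\alpha}$ regularity and the dimension bound have remained the best results for higher eigenvalues; see also \cite{STTZ}.

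We remove the restrictions on $F$ and sharpen both conclusions. In fact the cost plays no role, and only the following property is used.

\begin{definition}
A partition $\omega\in\cQ_m(\Omega)$ is \emph{efficient} (weakly Pareto optimal) if no $\omega'\in\cQ_m(\Omega)$ satisfies $\lambda_j(\omega_i')<\lambda_j(\omega_i)$ for all $i$ and all $j\in J_i$.
\end{definition}

\begin{definition}\label{def:reg}
An open partition is \emph{analytically regular} if its interface $\Gamma=\Omega\setminus\bigcup_i\omega_i$ is a disjoint union $\cR\cup\cS$, with $\cS$ closed in $\Omega$, and:
\begin{enumerate}
\item[1.] near each point of $\cR$, the set $\Gamma$ is a real analytic hypersurface separating two different cells;
\item[2.] $\cS$ is $(N-2)$--rectifiable, and for each compact $K\subset\Omega$ there is $C$ such that
\[
|B_r(\Gamma\cap K)|\le Cr,\qquad |B_r(\cS\cap K)|\le Cr^2\qquad(0<r\le1),
\]
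where $B_r(A)$ is the $r$--neighborhood of $A$. In particular $\cH^{N-1}(\Gamma\cap K)$ and $\cH^{N-2}(\cS\cap K)$ are finite.
\end{enumerate}
\end{definition}

Our main result is the following.

\begin{theorem}\label{thm:main}
Let $\omega\in\cQ_m(\Omega)$ be efficient, and set
\[
\tw_i=\{x\in\Omega:\ |B_r(x)\setminus\omega_i|=0\text{ for some }r>0\}.
\]
\begin{enumerate}
\item[(i)] The partition $\tw$ is analytically regular, $\omega_i\subset\tw_i$ up to a set of zero capacity, and $|\tw_i\setminus\omega_i|=0$.
\item[(ii)] For each $i$ there are $1\le n_i\le k_i$ and $L^2$--orthonormal eigenfunctions $u^i_1,\dots,u^i_{n_i}$ of $\omega_i$, with eigenvalues in $\{\lambda_j(\omega_i):j\in J_i\}$, which are also eigenfunctions of $\tw_i$. They are locally Lipschitz in $\Omega$ and analytic in $\tw_i$ up to $\cR$, and they vanish quasi-everywhere on $\tw_i\setminus\omega_i$.
\item[(iii)] There are $a^i_l>0$ such that, where $\cR$ separates $\tw_i$ from $\tw_j$,
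\begin{equation}\label{eq:refl}
\sum_{l=1}^{n_i}a^i_l|\nabla u^i_l|^2=\sum_{l=1}^{n_j}a^j_l|\nabla u^j_l|^2\ne0.
\end{equation}
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:F}
Let $F$ be nondecreasing in each variable.
\begin{enumerate}
\item[(a)] Assume that $F(\xi)<F(\eta)$ whenever every coordinate of $\xi$ is smaller than the corresponding one of $\eta$. Then Theorem \ref{thm:main} applies to every minimizer $\omega$, in $\cP_m(\Omega)$ or in $\cQ_m(\Omega)$, and $\tw$ is a minimizer in both classes.
\item[(b)] Assume that $F$ is lower semicontinuous, and that $F(\xi)\to+\infty$ as $|\xi|\to\infty$ with all coordinates at least $\lambda_1(\Omega)$. Then \eqref{eq:P} has an analytically regular solution.
\item[(c)] If $J_i=\{1,\dots,k_i\}$ and $F$ is strictly increasing in each variable, then every minimizer satisfies $\omega_i=\tw_i$ up to a set of zero capacity.
\end{enumerate}
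\end{corollary}

Parts (a) and (b) apply to the costs of Theorem \ref{thm:RTT}, to those of \cite{TZ}, and to $\max_i\lambda_{k_i}(\omega_i)$. Our second theorem concerns the singular points. Let $\gamma(x)$ be the order of vanishing at $x$ of the vector $U=(\sqrt{a^i_l}\,u^i_l)_{i,l}$, defined through Almgren's quotient in Subsection \ref{ss:alm}.

\begin{theorem}\label{thm:sing}
In Theorem \ref{thm:main} one can take $\cR=\Gamma\cap\{\gamma=1\}$ and $\cS=\Gamma\cap\{\gamma\ge3/2\}$. Let $x_0\in\cS$.
\begin{enumerate}
\item[(i)] If $N=2$, then $2\gamma(x_0)\in\N$. Near $x_0$ the interface consists of finitely many arcs issuing from $x_0$ and $C^1$ up to $x_0$. The angles between them are positive integer multiples of $\pi/\gamma(x_0)$.
\item[(ii)] Let $N\ge3$. If $\gamma(x_0)=3/2$ and $x_0$ lies in the closure of three cells, then near $x_0$ the set $\cS$ is an $(N-2)$--dimensional $C^{1,\alpha}$ manifold, for some $\alpha>0$. Moreover $\cR$ consists there of three sheets, whose tangent planes extend H\"older continuously to $\cS$ and meet there at $120^\circ$.
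\end{enumerate}
\end{theorem}

\begin{remark}
These statements are sharp in several respects. Let $\Omega=(0,\pi)^2\times(0,1)^{N-2}$, and let $Q_1,\dots,Q_4$ be the four nodal boxes of its fourth eigenfunction. By the min--max principle, $\max\{\lambda_3(\omega_1),\lambda_1(\omega_2)\}\ge\lambda_4(\Omega)$ for every partition. Equality holds for $\omega_2=Q_4$ and any open set $\omega_1$ with $Q_1\cup Q_2\cup Q_3\subset\omega_1\subset\Omega\setminus\overline{Q_4}$. So minimizers may contain wild cracks, and one has to pass to $\tw$. In this example $\cH^{N-2}(\cS)>0$, the angles along $\cS$ are unequal, and the first eigenfunction of $\tw_1$ is not Lipschitz near $\cS$. The value $\gamma=3/2$ is attained by the optimal three-partition of the disc \cite{Su}.
\end{remark}

\begin{remark}
All our results are interior ones, and $\partial\Omega$ is arbitrary. For $N\ge3$ we do not obtain a local description near the singular points not covered by Theorem \ref{thm:sing}(ii). These include the points of order $3/2$ where only two cells meet.
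\end{remark}

\section{Strategy of the proofs and intermediate results}

The proofs in \cite{RTT,TZ} approximate the problem by strongly competing systems. We work directly with the given partition. For integers $n_1,\dots,n_m\ge0$, consider the bouquet of Euclidean spaces
\[
X=\Big\{a=(a^1,\dots,a^m)\in\prod_i\R^{n_i}:\text{ at most one }a^i\text{ is nonzero}\Big\},
\]
with distance $d(a,b)=\sum_i|a^i-b^i|$. We call $a^i$ the $i$--th \emph{group} of $a$. A \emph{block matrix} is one that preserves each $\R^{n_i}$.

\begin{definition}
Let $D\subset\R^N$ be open and connected, and $\kappa\ge0$. A map $U\in H^1_{\rm loc}(D;X)$ belongs to $\cM_\kappa(D)$ if, for some symmetric block matrix $0\le\Lambda\le\kappa I$,
\begin{equation}\label{eq:min}
\int_{D'}\big(|\nabla U|^2-\Lambda U\cdot U\big)\le\int_{D'}\big(|\nabla V|^2-\Lambda V\cdot V+2\kappa\,d(U,V)^2\big)
\end{equation}
whenever $D'\Subset D$ and $V\in H^1_{\rm loc}(D;X)$ equals $U$ outside a compact subset of $D'$.
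\end{definition}

The class $\cM_0$ consists of the energy minimizing maps into $X$. If $U\in\cM_\kappa$, then $cU(x+r\,\cdot)\in\cM_{\kappa r^2}$. The first intermediate result is an extremality condition.

\begin{theorem}\label{thm:ext}
Let $\omega$ be efficient and $\kappa=\max_i\lambda_{k_i}(\omega_i)$. There exist integers $0\le n_i\le k_i$, not all zero, numbers $a^i_l>0$, and orthonormal eigenfunctions $u^i_1,\dots,u^i_{n_i}$ of $\omega_i$ with eigenvalues in $\{\lambda_j(\omega_i):j\in J_i\}$, such that $U=(\sqrt{a^i_l}\,u^i_l)\in\cM_\kappa(\Omega)$. The matrix $\Lambda$ is the diagonal matrix of these eigenvalues.
\end{theorem}

For multiple eigenvalues, weights giving \emph{stationarity} are classically found by separating convex sets, as in \cite{EI}. We need \emph{minimality}, and the geodesics of $X$ depend on the weights. We therefore maximize a dual function over all weights, in the spirit of Negishi's method in welfare economics \cite{Ne}.

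The second intermediate result is local.

\begin{theorem}\label{thm:loc}
Let $0\not\equiv U\in\cM_\kappa(D)$, and set
\[
O_i=D\setminus\bigcup_{j\ne i}\supp U^j,\qquad\Gamma=\Gamma(U)=D\setminus\bigcup_iO_i.
\]
Then $U$ is locally Lipschitz, $|\{U=0\}|=0$, the sets $O_i$ are disjoint, and $-\Delta U^i=\Lambda U^i$ in $O_i$. The set $\Gamma$ has the properties listed in Definition \ref{def:reg} and Theorem \ref{thm:sing}. Each $U^i$ is analytic in $O_i$ up to $\cR$, and $|\nabla U^i|=|\nabla U^j|\ne0$ where $\cR$ separates $O_i$ from $O_j$.
\end{theorem}

The Lipschitz bound and the use of the frequency follow the theory of harmonic maps into nonpositively curved spaces \cite{GS,KS}. Analyticity comes from a direct improvement of flatness and the hodograph transform of \cite{KNS}. For the measure estimates we use the frequency pinching of \cite{NV,DMSV,Al}. Related results are known for maps into F--connected and DM complexes \cite{De,SS}, but $X$ is in general not of these types. In place of the Reifenberg theorem and the covering argument of those papers we use a short entropy computation.

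\medskip
\noindent\textbf{Notation.} We write $\|f\|_{x,r}=\sup_{B_r(x)}|f|$. Sobolev functions are identified with their quasi-continuous representatives, and ``q.e.'' means up to a set of zero capacity.

Theorem \ref{thm:ext} is proved in Section \ref{sec:ext} and Theorem \ref{thm:loc} in Sections \ref{sec:reg} and \ref{sec:sing}. The results of the Introduction are deduced in Section \ref{sec:end}, and the entropy lemma is in the Appendix.

\section{The extremality condition}\label{sec:ext}

\subsection{Preliminaries}

Define a Lipschitz retraction $\pi:\prod_i\R^{n_i}\to X$ by
\[
\pi(z)^i=\Big(|z^i|-\sum_{j\ne i}|z^j|\Big)^+\frac{z^i}{|z^i|}.
\]
The geodesic from $a$ to $b$ is $[a,b]_t=\pi((1-t)a+tb)$. Being a union of Euclidean spaces glued at a point, $X$ is CAT(0) \cite[Chapter II.11]{BH}, so that
\begin{equation}\label{eq:cat}
2d([a,b]_{1/2},c)^2\le d(a,c)^2+d(b,c)^2-\tfrac12d(a,b)^2.
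\end{equation}
The next lemma is an explicit form of the convexity inequalities of \cite{KS}.

\begin{lemma}\label{lem:conv}
Let $U,V\in H^1(D;X)$, let $\eta:D\to[0,1]$ be Lipschitz, and put $\rho=d(U,V)$, $U_\eta=[U,V]_\eta$, $V_\eta=[U,V]_{1-\eta}$. Let $q(a)=\Lambda a\cdot a$, where $0\le\Lambda\le\kappa I$ is a block matrix. Then, almost everywhere,
\begin{align}
|\nabla U_\eta|^2+|\nabla V_\eta|^2&\le|\nabla U|^2+|\nabla V|^2-2\nabla\rho\cdot\nabla(\eta\rho)+2|\nabla(\eta\rho)|^2,\label{eq:c1}\\
q(U)+q(V)&\le q(U_\eta)+q(V_\eta)+2\kappa\eta(1-\eta)\rho^2.\label{eq:c2}
\end{align}
\end{lemma}

\begin{proof}
Where $U$ and $V$ lie in the same $\R^{n_i}$, put $Z=V-U$, so that $U_\eta=U+\eta Z$ and $V_\eta=V-\eta Z$. Expanding, the right side of \eqref{eq:c1} minus the left side equals $2\eta(1-\eta)(|\nabla Z|^2-|\nabla\rho|^2)\ge0$.

Elsewhere $U=r\sigma$ and $V=s\tau$, with $r,s>0$ and unit vectors $\sigma,\tau$ in different factors. Then $U_\eta=f^+\sigma+f^-\tau$ and $V_\eta=g^+\sigma+g^-\tau$, where $f=r-\eta\rho$ and $g=-s+\eta\rho$. The radial parts of the gradients obey the previous computation for the scalar pair $(r,-s)$. For the angular parts use $(f^+)^2+(g^+)^2\le r^2$ and $(f^-)^2+(g^-)^2\le s^2$.

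Finally, along a unit speed geodesic $q$ is $C^{1,1}$ with second derivative at most $2\kappa$. This gives \eqref{eq:c2}.
\end{proof}

\subsection{Construction of the weights. Proof of Theorem \ref{thm:ext}}

Take first $n_i=k_i$, and let $k=\sum_ik_i$. Let $\bar u\in H^1_0(\Omega;X)$ have as $i$--th group the first $k_i$ orthonormal eigenfunctions of $\omega_i$. For $v\in H^1_0(\Omega;X)$ consider the $k\times k$ block matrices
\[
A(v)=\Big(\int_\Omega\nabla v_a\cdot\nabla v_b\Big)_{a,b},\qquad B(v)=\Big(\int_\Omega v_av_b\Big)_{a,b}.
\]
Then $B(\bar u)=I$, and $\Lambda:=A(\bar u)$ is diagonal. Let $\Lambda^*\ge\Lambda$ be obtained by replacing each entry $\lambda_l(\omega_i)$ with $\lambda_j(\omega_i)$, where $j$ is the least element of $J_i$ with $j\ge l$. Set
\[
G(v)=\diag\big(A(v)-\Lambda^*,\ A(v)-\kappa B(v)-\Lambda^*+\kappa I\big),
\]
and observe that $G(\bar u)\le0$.

\medskip
\noindent\emph{Step 1. $G(v)$ is never negative definite.}
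Suppose it is. Let $j\in J_i$ and $\lambda=\lambda_j(\omega_i)\le\kappa$. A convex combination of the two blocks gives $A(v)-\lambda B(v)<\Lambda^*-\lambda I$. The right side is nonpositive on the first $j$ coordinates of the $i$--th group. Hence $v^i_1,\dots,v^i_j$ span a $j$--dimensional space on which the Rayleigh quotient is less than $\lambda$, and so $\lambda_j(\{v^i\ne0\})<\lambda_j(\omega_i)$. The sets $\{v^i\ne0\}$ are quasi-open and q.e.\ disjoint. This contradicts efficiency.

\medskip
\noindent\emph{Step 2. A strictly convex problem.}
A \emph{weight} is a matrix $W=\diag(P_1,P_2)$, where $P_1,P_2\ge0$ are symmetric block matrices. Put $P=P_1+P_2$, $|a|_P^2=Pa\cdot a$, $d_P(a,b)=d(P^{1/2}a,P^{1/2}b)$, and
\begin{align*}
\cL(v,W)&=\tr(WG(v))+2\kappa\int_\Omega d_P(v,\bar u)^2\\
&=\int_\Omega\big(|\nabla v|_P^2-\kappa|v|_{P_2}^2+2\kappa\,d_P(v,\bar u)^2\big)+\mathrm{const}(W).
\end{align*}
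Since $|v|_{P_2}^2\le2d_P(v,\bar u)^2+2|\bar u|_P^2$, we have $\cL(v,W)\ge\int|\nabla v|_P^2-C\tr W$. So, for $W>0$, the functional $\cL(\cdot,W)$ has a minimizer $v_W$. Let $w$ be the pointwise $d_P$--midpoint of two maps $v,v'$. After the change of variables $a\mapsto P^{1/2}a$, Lemma \ref{lem:conv} with $\eta=1/2$ and \eqref{eq:cat} give
\[
2\cL(w,W)\le\cL(v,W)+\cL(v',W)-\frac\kappa2\int_\Omega d_P(v,v')^2.
\]
Thus $v_W$ is unique. The function $g(W)=\cL(v_W,W)$ is upper semicontinuous and homogeneous of degree one, and $g(W)\le\cL(\bar u,W)\le0$.

\medskip
\noindent\emph{Step 3. Maximization over the weights.}
Given $\ep>0$, let $W=W_\ep$ maximize $g+\ep\log\det$ among positive definite weights of trace one. Let $W'$ be any weight of trace one, and put $v_t=v_{W+tW'}$ for $t>0$. We compare $W$ with $(W+tW')/(1+t)$, using $\det(W+tW')\ge\det W$. Since $d_P$ increases with $P$, we find
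\[
\cL(v_t,W)+t\tr(W'G(v_t))\le g(W+tW')\le(1+t)\big(g(W)+2k\ep t\big).
\]
The maps $v_t$ are bounded in $H^1_0$. So, as $t\to0$, they form a minimizing family for $\cL(\cdot,W)$, and by uniqueness $v_t\rightharpoonup v_W$. Since $\cL(v_t,W)\ge g(W)$, the same inequality gives $\tr(W'G(v_t))\le g(W)+2k\ep(1+t)$. By weak lower semicontinuity,
\[
\tr(W'G(v_W))\le g(W)+2k\ep.
\]
By Step 1 we can choose $W'$ so that the left side is nonnegative. Therefore $\cL(v,W_\ep)\ge g(W_\ep)\ge-2k\ep$ for every $v$. Letting $\ep\to0$ along a subsequence, we obtain a weight $W$ of trace one such that
\begin{equation}\label{eq:lag}
\cL(v,W)\ge0\qquad\text{for all }v\in H^1_0(\Omega;X).
\end{equation}

\noindent\emph{Step 4. Conclusion.}
We have $\cL(\bar u,W)=\tr(P(\Lambda-\Lambda^*))\le0$. By \eqref{eq:lag} equality holds. Hence $\bar u$ minimizes $\cL(\cdot,W)$, and $P$ vanishes on the coordinates where $\Lambda<\Lambda^*$.

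Now take $v=(I+tC)\bar u$, with $C$ any block matrix. The term containing $d_P$ is $O(t^2)$, and differentiation at $t=0$ yields $\tr(\Lambda PC)=\kappa\tr(P_2C)$. Thus $\Lambda P=\kappa P_2$, and by symmetry $P$ commutes with $\Lambda$. After an orthogonal change of basis in each eigenspace, $P=\diag(a^i_l)$. We discard the coordinates with $a^i_l=0$ and multiply the others by $\sqrt{a^i_l}$. Then the minimality of $\bar u$ becomes \eqref{eq:min}. \qed

\section{Regularity of the interface}\label{sec:reg}

In this section and the next, $0\not\equiv U\in\cM_\kappa(D)$. The term $d(U,V)^2$ in \eqref{eq:min} is quadratic, so it disappears from all first variations.

\subsection{Lipschitz continuity and Almgren's monotonicity formula}\label{ss:alm}

The variation $V=(1+t\phi)U$ gives
\begin{equation}\label{eq:outer}
\tfrac12\Delta|U|^2=|\nabla U|^2-\Lambda U\cdot U.
\end{equation}
We will use the mean value inequality: if $f\ge0$ and $\Delta f\ge-2\kappa f$ in $B_r$, with $\kappa r^2\le1$, then $\sup_{B_{r/2}}f\le Cr^{-N}\int_{B_r}f$.

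\begin{lemma}\label{lem:lip}
If $B_r(x)\Subset D$ and $\kappa r^2\le1$, then
\[
\|U\|_{x,r/2}^2+r^2\|\nabla U\|_{x,r/2}^2\le Cr^{-N}\int_{B_r(x)}|U|^2.
\]
\end{lemma}

\begin{proof}
The bound on $U$ follows from \eqref{eq:outer}. The translate $V=U(\cdot+h)$ also satisfies \eqref{eq:min}. Use $U_\eta$ and $V_\eta$ as competitors for $U$ and $V$, with $\eta=t\phi$ and $0\le\phi\in C_c^\infty$. Add the two inequalities, apply Lemma \ref{lem:conv}, divide by $t$ and let $t\to0$. We get $\int\nabla\rho\cdot\nabla(\phi\rho)\le\kappa\int\phi\rho^2$, and so $\Delta\rho^2\ge-2\kappa\rho^2$. The mean value inequality bounds $\rho^2$ by $C|h|^2r^{-N}\int_{B_{3r/4}(x)}|\nabla U|^2$ in $B_{r/2}(x)$. The last integral is estimated by testing \eqref{eq:outer} with a cut-off function.
\end{proof}

In $O_i$ the group $U^i$ can be varied freely, so $-\Delta U^i=\Lambda U^i$ there. Consequently, if $\Psi\ge0$ is convex and $1$--Lipschitz with $\Psi(0)=0$, then
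\begin{equation}\label{eq:sub}
\Delta\Psi(U^i)\ge-\kappa|U^i|\quad\text{in }D,
\end{equation}
because this holds wherever the nonnegative function $\Psi(U^i)$ is positive. We also have a vector version of the inequalities of \cite{CTV}: for each unit vector $e\in\R^{n_i}$,
\begin{equation}\label{eq:super}
\Delta b\le\kappa|U|,\qquad\text{where }b=e\cdot U^i-\sum_{j\ne i}|U^j|.
\end{equation}
Indeed, let $\phi\ge0$, $t>0$ and $V=\pi(U+t\phi e)$. Then $d(U,V)=t\phi$. As in Lemma \ref{lem:conv}, $|\nabla V|^2\le|\nabla U|^2+2t\nabla b\cdot\nabla\phi+t^2|\nabla\phi|^2$. Now use \eqref{eq:min} and let $t\to0$.

Finally, the variation $V(z)=U(z+t\xi(z))$ gives, for $\xi\in C_c^\infty(D;\R^N)$,
\begin{equation}\label{eq:inner}
\int(|\nabla U|^2-\Lambda U\cdot U)\operatorname{div}\xi=2\int\sum_{a,b}(\partial_aU\cdot\partial_bU)\,\partial_a\xi_b.
\end{equation}
With radial fields we obtain, for almost every $r$,
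\begin{equation}\label{eq:poh}
\int_{B_r}\big((N-2)|\nabla U|^2-N\Lambda U\cdot U\big)=r\int_{\partial B_r}\big(|\nabla U|^2-2|\partial_nU|^2-\Lambda U\cdot U\big).
\end{equation}

For $B_r(x)\Subset D$ and $\kappa r^2\le1$, define
\[
H(x,r)=r^{1-N}\int_{\partial B_r(x)}|U|^2,\qquad E(x,r)=r^{2-N}\int_{B_r(x)}(|\nabla U|^2-\Lambda U\cdot U).
\]
By \eqref{eq:outer} and \eqref{eq:poh}, we have $E=r^{2-N}\int_{\partial B_r}U\cdot\partial_nU$ and
\[
H'=\frac{2E}r,\qquad E'=2r^{2-N}\int_{\partial B_r}|\partial_nU|^2-2r^{1-N}\int_{B_r}\Lambda U\cdot U.
\]
The last identity is the extremality condition of \cite{RTT}. For $s\le r$ we have $H'(s)\ge-\frac{2\kappa s}N\sup_{(0,r]}H$. Hence
\begin{equation}\label{eq:H}
H(x,s)\le2H(x,r)\quad(s\le r),\qquad\int_{B_r(x)}|U|^2\le r^NH(x,r).
\end{equation}
Where $H>0$, put $\cN=E/H$ and $\cN^*=\cN+\kappa r^2\ge0$. Then
\begin{equation}\label{eq:Nprime}
\partial_r\cN=\frac2{r^NH}\int_{\partial B_r(x)}|(z-x)\cdot\nabla U-\cN U|^2-\frac2{r^{N-1}H}\int_{B_r(x)}\Lambda U\cdot U,
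\end{equation}
and \eqref{eq:H} gives the monotonicity formula
\begin{equation}\label{eq:mono}
\partial_r\cN^*(x,r)\ge\frac2{r^NH}\int_{\partial B_r(x)}|(z-x)\cdot\nabla U-\cN U|^2.
\end{equation}

Since $(\log H)'=2\cN/r$ and $\cN^*$ is nondecreasing, $H(x,r)$ cannot tend to zero as $r$ decreases to a positive value. As $D$ is connected, $\{U=0\}$ has empty interior and $H>0$. Therefore the $O_i$ are disjoint, and $\Gamma$ is the set of points that lie in at least two of the sets $\supp U^i$.

The limit $\gamma(x)=\cN(x,0^+)$ is upper semicontinuous. For every $\ep>0$ and small $r$,
\begin{equation}\label{eq:order}
c\,r^{2\gamma(x)+\ep}\le H(x,r)\le Cr^{2\gamma(x)}.
\end{equation}
For $x$ in a compact set and $R$ small, $\cN^*(x,R)$ is bounded. With Lemma \ref{lem:lip} this gives, uniformly for $r\le R$,
\begin{equation}\label{eq:doub}
H(x,R)\le(R/r)^CH(x,r),\qquad\|U\|_{x,2r}+r\|\nabla U\|_{x,2r}\le C\|U\|_{x,r}.
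\end{equation}
So each small ball contains a ball of comparable radius on which $U\ne0$. By Lebesgue's density theorem, $|\{U=0\}|=0$.

\subsection{Compactness of blowup sequences and a Clean-Up lemma}

Set $U_{x,r}=U(x+r\,\cdot)/\sqrt{H(x,r)}$. A \emph{blowup sequence} is a sequence $U_n=U_{x_n,r_n}$ with $x_n\to x\in D$ and $r_n\to0$.

\begin{lemma}\label{lem:comp}
Up to a subsequence, a blowup sequence converges locally uniformly and in $H^1_{\rm loc}$ to a nonzero $V\in\cM_0(\R^N)$. For all $s>0$,
\[
\liminf_n\gamma(x_n)\le\cN_V(0,s)\le\gamma(x).
\]
If the two bounds agree, $V$ is homogeneous of degree $\gamma(x)$.
\end{lemma}

\begin{proof}
By \eqref{eq:doub} the maps $U_n$ are locally uniformly Lipschitz. So a subsequence converges locally uniformly to some $V$ with $H_V(0,1)=1$.

Let $V'$ equal $V$ outside a compact subset of a ball $B$. Let $\eta$ be a cut-off function supported in $B$ and equal to $1$ on that subset. Test \eqref{eq:min} for $U_n$ with $\pi(\eta V'+(1-\eta)U_n)$. We get
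\[
\limsup_n\int_B|\nabla U_n|^2\le\int_B|\nabla V'|^2+C|B\cap\{\eta<1\}|,
\]
with $C$ independent of $\eta$. This proves the minimality of $V$ and, taking $V'=V$, strong convergence. Thus $\cN_V(0,s)=\lim\cN(x_n,sr_n)$, and the remaining claims follow from \eqref{eq:mono}.
\end{proof}

The next lemma extends the Clean-Up results of \cite{CKL,RTT} to points of any order.

\begin{lemma}\label{lem:clean}
For each compact $K\subset D$ there are $c,r_0>0$ such that
\[
\|U^i\|_{x,r}\ge c\|U\|_{x,r}\qquad\text{for }x\in K\cap\supp U^i,\ r\le r_0.
\]
\end{lemma}

\begin{proof}
Let $x$ range in a compact neighborhood of $K$, and put $\theta(x,r)=\|U^i\|_{x,r}/\|U\|_{x,r}$. If $\theta(x,r)\le c$, then $|U|\le c\|U\|_{x,r}$ on $\{U^i\ne0\}\cap B_r(x)$. Every blowup limit has a zero set of measure zero. So, by Lemma \ref{lem:comp}, for each $\delta>0$ we can choose $c$ and $r_0$ so that $\theta(x,r)\le c$ implies $|\{U^i\ne0\}\cap B_r(x)|\le\delta r^N$.

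In that case \eqref{eq:sub} and the mean value inequality give $\|U^i\|_{x,r/2}\le C\delta\|U^i\|_{x,r}$. For small $\delta$, \eqref{eq:doub} then yields $\theta(x,r/2)\le\theta(x,r)/2$. Iterating, $\theta(x,2^{-n}r)\to0$, which forces $U^i(x)=0$. So $\theta(x,r)>c$ wherever $U^i(x)\ne0$, and the lemma follows by continuity.
\end{proof}

We record two consequences. First, by \eqref{eq:doub}, the set $\{U^i\ne0\}$ has positive lower density at every point of $\supp U^i$. Second, for a blowup sequence $U_n\to V$,
\begin{equation}\label{eq:supp}
z_n\in\supp U_n^i,\quad z_n\to z\quad\Longrightarrow\quad z\in\supp V^i.
\end{equation}

Let $Y_1,Y_2,Y_3$ be the restrictions of $|\operatorname{Re}(x_1+ix_2)^{3/2}|$ to its three nodal sectors, extended by zero. A \emph{$Y$--map} is a rotation in $\R^N$ of $\sum_lY_le_l$, where $e_1,e_2,e_3$ are nonzero vectors of equal length in three different factors of $X$.

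We use the following theorem, proved in \cite{HHT2} for $N=3$ and in \cite[Corollary 3.6]{OV} in general; see also \cite{ST}. It is elementary for $N=2$. \emph{Three disjoint domains $D_l\subset\partial B_1$ satisfy $\max_l\lambda_1(D_l)\ge\mu:=\frac32(N-\frac12)$. If equality holds, they are the lunes $\partial B_1\cap\{Y_l>0\}$, up to a rotation and null sets.}

\begin{lemma}\label{lem:hom}
Let $V\in\cM_0(\R^N)$ be homogeneous of degree $\gamma$, with at least two nonzero groups. Then either $\gamma\ge3/2$, or $\gamma=1$ and
\begin{equation}\label{eq:flat}
V(x)=(p\cdot x)^+e+(p\cdot x)^-e',
\end{equation}
where $p\ne0$ and $e,e'$ are unit vectors in different factors. If $\gamma=3/2$ and at least three groups are nonzero, then $V$ is a $Y$--map.
\end{lemma}

\begin{proof}
Each nodal domain on $\partial B_1$ of a function $\xi\cdot V^i$ has first eigenvalue $\gamma(\gamma+N-2)$. If $\gamma<3/2$, no three such domains are disjoint. So exactly two groups are nonzero, and no function $\xi\cdot V^i$ changes sign. Hence the two groups are of the form $ue$ and $ve'$, with $u,v\ge0$. By \eqref{eq:super}, both $u-v$ and $v-u$ are superharmonic. Thus $u-v$ is a harmonic polynomial, necessarily of degree one.

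In the last case, pick one nodal domain from each of three groups. These domains are the three lunes. So each of the three groups is supported in one lune, and is a vector multiple of the first eigenfunction there. The other groups vanish. Applying \eqref{eq:super} near each wall shows that the three vectors have equal length.
\end{proof}

By \eqref{eq:supp}, a blowup limit with fixed center $x\in\Gamma$ has at least two nonzero groups. Hence $\Gamma=\cR\cup\cS$, where $\cR=\Gamma\cap\{\gamma=1\}$ and $\cS=\Gamma\cap\{\gamma\ge3/2\}$. The set $\cS$ is closed in $D$, and only two groups are present near a point of $\cR$.

\subsection{The set $\cR$ is locally an analytic hypersurface}

In this subsection $U=(u,v)$ has two groups, and $w=|u|-|v|$. We call a map of the form \eqref{eq:flat} \emph{flat}, with slope $p$.

\begin{lemma}\label{lem:impr}
There are $\ep_0,C>0$ with the following property. Let $\ep\le\ep_0$ and $\kappa\le\ep^2$. Let $U\in\cM_\kappa(B_1)$ satisfy $U(0)=0$ and $|U-L|\le\ep$ in $B_1$, where $L$ is flat with slope of length one. Then there is a flat map $L'$, with $|L'-L|\le C\ep$ in $B_1$, such that
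\[
|U-L'|\le C(\ep r^2+\ep^2)\quad\text{in }B_r,\qquad r\le1/8.
\]
\end{lemma}

\begin{proof}
Let $L=x_N^+e+x_N^-e'$. Where $x_N>\ep$ we have $u\cdot e>0$ and $v=0$. Where $x_N\le-\ep$ we have $u=0$. Put $u^\perp=u-(u\cdot e)e$.

The functions $|u^\perp|$ and $(u\cdot e)^-$ are at most $\ep$ and vanish for $x_N\le-\ep$. By \eqref{eq:sub}, their Laplacians are at least $-2\ep^2$. A barrier in a half-ball bounds both by $C\ep(x_N+\ep)^+$ in $B_{1/2}$. In particular $(u\cdot e)^-\le C\ep^2$ there. We claim that
\begin{equation}\label{eq:quad}
0\le|u|-u\cdot e\le C\ep^2\quad\text{in }B_{1/2}.
\end{equation}
For $x_N\le2\ep$, the middle term is at most $2(u\cdot e)^-+|u^\perp|\le C\ep^2$. For $x_N>2\ep$ we have $u\cdot e\ge x_N/2$, and it is at most $|u^\perp|^2/(2u\cdot e)\le C\ep^2$. The same estimates hold for $v$.

Now $b_-:=u\cdot e-|v|\le w\le|u|-v\cdot e'=:b_+$, and $b_+-b_-\le C\ep^2$ in $B_{1/2}$. By \eqref{eq:super}, $\Delta b_-\le2\ep^2$ and $\Delta b_+\ge-2\ep^2$. Let $h$ be harmonic in $B_{1/2}$ with the boundary values of $w$. The maximum principle gives $|w-h|\le C\ep^2$. Moreover $|h-x_N|\le2\ep$ and $|h(0)|\le C\ep^2$. Hence $p'=\nabla h(0)$ satisfies $|p'-e_N|\le C\ep$, and
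\begin{equation}\label{eq:w}
|w-p'\cdot x|\le C(\ep r^2+\ep^2)\quad\text{in }B_r.
\end{equation}

In the half-ball $B_{1/3}(\ep e_N)\cap\{x_N>\ep\}$ we have $|\Delta u^\perp|\le2\ep^2$ and $|u^\perp|\le\ep$. On its flat part, $|u^\perp|\le C\ep^2$. So $u^\perp$ is within $C\ep^2$ of a harmonic function of size $C\ep$ that vanishes on the flat part. By odd reflection there is $\xi\perp e$, with $|\xi|\le C\ep$, such that
\[
|u^\perp-x_N^+\xi|\le C(\ep r^2+\ep^2)\quad\text{in }B_r.
\]
For $x_N\le\ep$ this holds because both terms are $O(\ep^2)$. Together with \eqref{eq:quad} and \eqref{eq:w}, this gives
\[
u=(p'\cdot x)^+\frac{e+\xi}{|e+\xi|}+O(\ep r^2+\ep^2)\quad\text{in }B_r.
\]
The same argument applies to $v$, with the same $p'$.
\end{proof}

\begin{proposition}\label{prop:graph}
Let $U\in\cM_\kappa(B_2)$ satisfy $|U-x_N^+e-x_N^-e'|\le\ep$ in $B_2$, with $\ep$ small and $\kappa\le\ep^2$. Then, in $B_{1/2}$, the set $\{U=0\}=\Gamma=\cR$ is the graph of a function of $x'$ with $C^{1,3/4}$ norm at most $C\ep$. This graph is analytic, $u$ and $v$ are analytic up to it, and $|\nabla u|=|\nabla v|\ne0$ on it.
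\end{proposition}

\begin{proof}
\emph{Step 1. $C^{1,3/4}$ regularity.} Fix $r$, and then decrease $\ep_0$, so that $C(\ep r^2+\ep^2)\le\frac12\ep r^{7/4}$ in Lemma \ref{lem:impr}. Then $U(r\,\cdot)/(r|p'|)$ satisfies the hypotheses of that lemma with $\ep r^{3/4}$ in place of $\ep$, and we can iterate.

Each zero $y\in B_1$ of $U$ has $|y_N|\le\ep$, so the iteration can be started at $y$ with $2\ep$. We obtain flat maps $L_y$, with slopes $|p_y-e_N|\le C\ep$, such that
\begin{equation}\label{eq:exp}
|U(x)-L_y(x-y)|\le C\ep|x-y|^{7/4}\qquad(|x-y|\le1).
\end{equation}
In particular $\gamma(y)=1$ and $w(x)=p_y\cdot(x-y)+O(\ep|x-y|^{7/4})$. It follows that $|p_y-p_{y'}|\le C\ep|y-y'|^{3/4}$, and that a vertical line contains at most one zero. It contains at least one, because $w$ changes sign. This proves the claim on the graph.

By Schauder estimates, $u$ and $v$ are $C^{1,3/4}$ up to $\Gamma$. By \eqref{eq:exp}, $|\nabla u(y)|=|\nabla v(y)|=|p_y|$, and $w$ is $C^1$ with $\nabla w(y)=p_y$.

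\medskip
\noindent\emph{Step 2. $C^{2,1/2}$ regularity.} Above $\Gamma$ put $\sigma=u/|u|$. Then
\[
\Delta w=f:=|u||\nabla\sigma|^2-\Lambda u\cdot\sigma.
\]
Let $\delta=\dist(x,\Gamma)$ be small and attained at $y$. By \eqref{eq:exp} and interior estimates in $B_{\delta/2}(x)$, we have $|\nabla^j(u-L_y(\cdot-y))|\le C\delta^{7/4-j}$ at $x$, for $j=0,1,2$. Since $|u(x)|$ is comparable to $\delta$, we get $|\nabla\sigma|\le C\delta^{-1/4}$ and $|\nabla^2\sigma|\le C\delta^{-5/4}$. Therefore $|f|\le C\delta^{1/2}$ and $|\nabla f|\le C\delta^{-1/2}$.

The same holds below $\Gamma$. As $w\in C^1$, the distribution $\Delta w$ has no part on $\Gamma$, and so it belongs to $C^{0,1/2}$. Thus $w$ and $\Gamma$ are $C^{2,1/2}$, and so are $u$ and $v$ up to $\Gamma$.

\medskip
\noindent\emph{Step 3. Analyticity.} We may assume that the point considered is $0$, and that $L_0$ has slope $e_N$ and takes values along the first coordinate axes of the two factors. Use the coordinates $y=(x',u_1(x))$ above $\Gamma$ and $y=(x',v_1(x))$ below it. Both sides are mapped to a neighborhood of $0$ in $\{y_N\ge0\}$. Write the inverse maps as $x_N=\psi(y)$ and $x_N=\varphi(y)$, and denote by $\hat u_l,\hat v_l$, $l\ge2$, the other components as functions of $y$.

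These unknowns solve an analytic quasilinear second order system. At the origin $\nabla\psi=e_N$, $\nabla\varphi=-e_N$ and $\nabla\hat u_l=\nabla\hat v_l=0$. Hence the principal part of the linearized system there is, up to signs, the Laplacian acting on each unknown. On $\{y_N=0\}$ we have $\hat u_l=\hat v_l=0$ and $\psi=\varphi$, and the condition $|\nabla u|=|\nabla v|$ reads
\[
(\partial_N\varphi)^2\Big(1+\sum_{l\ge2}(\partial_N\hat u_l)^2\Big)=(\partial_N\psi)^2\Big(1+\sum_{l\ge2}(\partial_N\hat v_l)^2\Big).
\]
The linearized boundary conditions at the origin are Dirichlet conditions for $\hat u_l$ and $\hat v_l$, together with $\dot\psi=\dot\varphi$ and $\partial_N\dot\psi+\partial_N\dot\varphi=0$. No nonzero vector multiple of $e^{i\xi\cdot y'-|\xi|y_N}$, $\xi\ne0$, satisfies them. So the complementing condition holds.

A $C^{2,\alpha}$ solution of an analytic second order elliptic system, with analytic complementing boundary conditions of order at most one, is analytic up to the boundary \cite{Mo,KNS}. This concludes the proof.
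\end{proof}

Proposition \ref{prop:graph} applies, after rescaling, at each point of $\cR$. Combined with \eqref{eq:supp}, it also gives a stability statement.

\begin{corollary}\label{cor:stab}
Let $U_n\to V$ be a blowup sequence. If $z\notin\Gamma(V)$, then $\Gamma(U_n)$ avoids a neighborhood of $z$ for large $n$. If $z\in\cR(V)$, then in a neighborhood of $z$, for large $n$, the set $\Gamma(U_n)=\cR(U_n)$ is a single graph. These graphs are bounded in $C^{1,3/4}$ and converge to $\Gamma(V)$.
\end{corollary}

\subsection{Measure estimates and rectifiability}

Let $\Sigma_1=\{U=0\}\supset\Gamma$ and $\Sigma_2=\{\gamma\ge3/2\}\supset\cS$. Fix a compact set $K\subset D$ and a small $r_0>0$. For $y\in K$ and $R\le r_0$ define
\[
P_y(R)=\kappa R^2+\int_0^R(s/R)^N\,\partial_s\cN^*(y,s)\,ds.
\]
Since $\cN^*$ is bounded and monotone, Fubini's theorem gives
\begin{equation}\label{eq:sumP}
P_y(R)\le C,\qquad\int_0^{r_0}P_y(R)\,\frac{dR}R\le C.
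\end{equation}
Next we integrate \eqref{eq:mono} over the spheres $\partial B_s(y)$, $s\le R$. We use \eqref{eq:H}, the bound
\[
(\cN^*(y,R)-\cN(y,s))^2\le C\big(\cN^*(y,R)-\cN^*(y,s)+\kappa R^2\big),
\]
and an integration by parts in $s$. This yields
\begin{equation}\label{eq:pinch}
\int_{B_R(y)}|(z-y)\cdot\nabla U-\cN^*(y,R)U|^2\,dz\le CR^NH(y,R)P_y(R).
\end{equation}

\begin{lemma}\label{lem:plane}
Let $h\in\{1,2\}$ and let $r_0$ be small. For all $x\in\Sigma_h\cap K$ and $r\le r_0$ there is an affine subspace $L$ of dimension $N-h$ such that
\[
\dist(y,L)^2\le C(R/r)^Cr^2P_y(R)\qquad\text{for }y\in K,\quad|y-x|+r\le R\le r_0.
\]
\end{lemma}

\begin{proof}
Put $V=U_{x,r}$, and define $T:\R^N\times\R\to L^2(B_1)$ by $T(p,c)=p\cdot\nabla V+cV$.

We claim that $T$ has $h+1$ singular values bounded below by some $c_0>0$, uniformly in $x$ and $r\le r_0$. Otherwise Lemma \ref{lem:comp} gives a blowup limit $V$ for which $\dim\ker T\ge N+1-h$. It satisfies $V(0)=0$, and $\gamma_V(0)\ge3/2$ if $h=2$. Since $(0,1)\notin\ker T$, there is a vector $q$ such that $p\cdot\nabla V=(q\cdot p)V$ in $B_1$ for all $p$ in a subspace of dimension $N+1-h$.

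If $h=1$, then $V=e^{q\cdot z}V(0)=0$ in $B_1$, which is impossible. If $h=2$, then in suitable coordinates $V=e^{q'\cdot z'}g(z_N)$ near $0$. Here $|g(t)|\le C|t|^{3/2}$, and $g''=-|q'|^2g$ wherever $g\ne0$. The set $\{g\ne0\}$ is dense, and none of its components has two endpoints at distance less than $\pi/|q'|$. So $g$ solves the equation on some interval $(0,t_0)$, with zero Cauchy data at $0$. Then $g=0$ on that interval, a contradiction. The claim is proved.

Let $\Pi$ be the orthogonal projection onto the span $Z$ of the first $h+1$ right singular vectors of $T$. Let $T\zeta$, with $\zeta\in Z$, be the projection of $f=z\cdot\nabla V$ onto $T(Z)$. For every $\xi\in\R^{N+1}$,
\[
\|f-T\xi\|\ge\|T(\zeta-\Pi\xi)\|\ge c_0\dist(\xi,\zeta+Z^\perp).
\]
Take $\xi=((y-x)/r,\cN^*(y,R))$. Since $B_r(x)\subset B_R(y)$, \eqref{eq:pinch} and \eqref{eq:doub} give $\|f-T\xi\|^2\le C(R/r)^CP_y(R)$. The affine space $\zeta+Z^\perp$ has dimension $N-h$. Its projection onto $\R^N$, rescaled and enlarged if necessary, is the required $L$.
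\end{proof}

Let $x_0\in K$ and $\rho\le r_0/3$. By \eqref{eq:sumP} and Lemma \ref{lem:plane}, Lemma \ref{lem:entropy} applies to the rescaling of any $\delta\rho$--separated subset of $\Sigma_h\cap K\cap B_\rho(x_0)$. Such a subset has therefore at most $C\delta^{h-N}$ points. Consequently
\begin{equation}\label{eq:ahl}
|B_r(\Sigma_h\cap K)|\le Cr^h\quad(r\le1),\qquad\cH^{N-h}(\Sigma_h\cap K\cap B_\rho(x_0))\le C\rho^{N-h}.
\end{equation}

For $N=2$ this says that $\cS$ is locally finite. For $N\ge3$, let $\nu$ be the restriction of $\cH^{N-2}$ to $\cS\cap K$, and let
\[
\beta(x,r)^2=\inf_Lr^{-N}\int_{B_r(x)}\dist(y,L)^2\,d\nu(y),
\]
the infimum being over affine subspaces of dimension $N-2$. For $x\in\cS\cap K$, Lemma \ref{lem:plane} gives $\beta(x,r)^2\le Cr^{2-N}\int_{B_r(x)}P_y(2r)\,d\nu(y)$. By Fubini's theorem, \eqref{eq:ahl} and \eqref{eq:sumP},
\[
\int\!\!\int_0^{r_0/3}\beta(x,r)^2\,\frac{dr}r\,d\nu(x)\le C\int\!\!\int_0^{r_0/3}P_y(2r)\,\frac{dr}r\,d\nu(y)<\infty.
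\]
By the theorem of Azzam and Tolsa \cite{AT}, a set of finite $\cH^{N-2}$ measure is rectifiable if $\int_0^1\beta(x,r)^2\,dr/r<\infty$ at almost all of its points. Hence $\cS$ is rectifiable.

\section{Structure of the singular points}\label{sec:sing}

\subsection{The planar case}

Let $N=2$, $0\in\cS$ and $\gamma=\gamma(0)$. Let $V$ be a blowup limit with fixed center $0$. On each sector of $\{V\ne0\}$ we have $V=r^\gamma\sin(\gamma(\theta-\theta_0))e$ for some vector $e$. These sectors have opening $\pi/\gamma$ and their union is dense. So $n=2\gamma-2$ is a positive integer.

Consider the Hopf differential $\Phi=4\,\partial_zU\cdot\partial_zU$. By \eqref{eq:inner}, $\partial_{\bar z}\Phi=-\partial_z(\Lambda U\cdot U)$. In particular $\Phi_V$ is holomorphic. Computing on one sector,
\[
\Phi_V=c_Vz^n,\qquad c_V=-\gamma^2|e|^2e^{-2i\gamma\theta_0}\ne0.
\]
Thus $\{V=0\}$ consists of the $2\gamma$ half-lines on which $c_Vz^{2\gamma}\le0$.

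By \eqref{eq:order} and Lemma \ref{lem:lip}, $|U|+|z||\nabla U|\le C|z|^\gamma$. So $\Phi/z^n$ and its $\bar z$--derivative are bounded in a punctured disc. Therefore $\Phi=z^n(c+O(|z|^{1/2}))$ for some constant $c$. The Hopf differential of $U_{0,r}$ is $r^2\Phi(rz)/H(0,r)$. If $c=0$, it would tend to zero by \eqref{eq:order}, contradicting $c_V\ne0$. Hence $c\ne0$, and $c_V$ is a positive multiple of $c$.

So all blowup limits have the same zero set. For small $r$ the map $U$ does not vanish on the bisectors of the sectors, so the group present in each sector is also the same for all limits. By Corollary \ref{cor:stab}, for small $r$ the set $\Gamma(U_{0,r})\cap(B_2\setminus B_1)$ consists of exactly one arc for each half-line that separates different groups. As $r\to0$ this arc converges in $C^1$ to the half-line. This proves Theorem \ref{thm:sing}(i).

\subsection{Triple junctions}

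Let $\gamma(x_0)=3/2$ and $x_0\in T:=\bigcap_{i=1}^3\supp U^i$. By \eqref{eq:supp} and Lemma \ref{lem:hom}, no other group is present near $x_0$, and $\gamma\ge3/2$ on $T$. Let $\cY$ be the compact set of $Y$--maps in these three factors with $H(0,1)=1$. By Lemmas \ref{lem:comp} and \ref{lem:hom}, every blowup limit with centers $y_n\in T$, $y_n\to x_0$, belongs to $\cY$. From now on $y\in T$ is close to $x_0$ and $r$ is small, so that $U_{y,r}$ is as close to $\cY$ as we wish.

Put
\[
\mathcal W(V)=\int_{B_1}|\nabla V|^2-\frac32\int_{\partial B_1}|V|^2,\qquad Q(f)=\int_{\partial B_1}(|\nabla_\theta f|^2-\mu|f|^2).
\]
Let $\hat f$ denote the $\frac32$--homogeneous extension of $f$. Then $\mathcal W(\hat f)=Q(f)/(N+1)$.

We use the epiperimetric inequality of \cite[Theorem 1.2]{OV}. \emph{There is $\ep_1>0$ with the following property. Let $f=(f_1,f_2,f_3)$ be Lipschitz on $\partial B_1$, with nonnegative components whose positivity sets are disjoint. Suppose that $\hat f$ is close enough to $(Y_1,Y_2,Y_3)$ in $H^1(B_1)$, and that the corresponding positivity sets are close enough in Hausdorff distance. Then $f$ has an extension $u$ to $B_1$, with nonnegative components and $u_iu_j=0$ for $i\ne j$, such that $\mathcal W(u)\le(1-\ep_1)\mathcal W(\hat f)$.} We first extend it to vector valued groups.

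\begin{lemma}\label{lem:epi}
There is $\ep\in(0,1/2)$ such that the trace $c$ of $U_{y,r}$ on $\partial B_1$ has an extension $V\in H^1(B_1;X)$ with $\mathcal W(V)\le(1-\ep)\mathcal W(\hat c)$.
\end{lemma}

\begin{proof}
Let $G_i=\{c^i\ne0\}$. By uniform convergence and \eqref{eq:supp}, $G_i$ lies between an inner and an outer approximation of the $i$--th lune. Hence $\lambda_2(G_i)\ge\mu+\sigma$ for a fixed $\sigma>0$. The normalized first eigenfunction $\phi_i\ge0$ of $G_i$ is $H^1$--close to that of the lune. It is positive on the component of $G_i$ that contains the inner approximation.

Write $c^i=\phi_ie_i+\zeta^i$, where $e_i\in\R^{n_i}$ and the components of $\zeta^i$ are orthogonal to $\phi_i$. Put $f=(\phi_ie_i)_i$. Then
\[
Q(c)=Q(f)+Q(\zeta),\qquad Q(\zeta)\ge\sigma\|\zeta\|_{L^2}^2.
\]
For $\eta:[0,1]\to[0,1]$ with $\eta(1)=1$, the map $V_0(t\theta)=t^{3/2}(f(\theta)+\eta(t)\zeta(\theta))$ takes values in $X$ and has trace $c$. By orthogonality,
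\[
\mathcal W(V_0)=\mathcal W(\hat f)+\int_0^1t^N\big(\eta^2Q(\zeta)+t^2\eta'^2\|\zeta\|_{L^2}^2\big)\,dt.
\]
For $\eta=t^s$ the integral is at most $(1+s^2/\sigma)Q(\zeta)/(N+1+2s)$. So we can fix small $s,\rho,\ep_2>0$ such that, for $\eta=(t^s-\rho^s)^+/(1-\rho^s)$, it is at most $(1-\ep_2)\mathcal W(\hat\zeta)$.

In $B_\rho$ we have $V_0=\hat f$. If $\mathcal W(\hat f)\le0$, take $V=V_0$. Otherwise apply the scalar inequality to $(|e_i|\phi_i)_i$, after a rotation and a normalization. (The Lipschitz assumption is met by approximating $\phi_i$ in $H^1_0(G_i)$ and passing to the weak limit.) Multiply the resulting components by $e_i/|e_i|$, and use this map, rescaled, in $B_\rho$. This lowers $\mathcal W$ by at least $\ep_1\rho^{N+1}\mathcal W(\hat f)$. In both cases the lemma holds with $\ep=\min\{\ep_2,\ep_1\rho^{N+1}\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sing}(ii)]
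\emph{Step 1. Decay.} Let $\theta(r)=\cN^*(y,r)-3/2\ge0$. From \eqref{eq:poh} and \eqref{eq:Nprime} we get, for almost every $r$,
\[
(N+1)\mathcal W(\hat c)=\tfrac12r\theta'+(N+1)\theta+\theta^2+O(r^2).
\]
On the other hand, \eqref{eq:min} and Lemma \ref{lem:epi} give $\theta\le(1-\ep)\mathcal W(\hat c)+Cr^2$. Since we may assume $\theta\le\ep$, it follows that $r\theta'\ge2\ep\theta-Cr^2$. Thus $\theta(r)\le Cr^{2\ep}$, uniformly in $y$.

By \eqref{eq:mono}, $\|r\partial_rU_{y,r}\|_{L^2(\partial B_1)}^2\le\frac12r\theta'$. Summing over dyadic intervals, we find $Y^y\in\cY$ such that $\|U_{y,r}-Y^y\|_{L^2(\partial B_1)}\le Cr^\ep$. Moreover $H(y,sr)/H(y,r)=s^3(1+O(r^{2\ep}))$ for $s\le4$, so the same bound holds in $L^2(B_4)$. The maps are uniformly Lipschitz, and by interpolation
\begin{equation}\label{eq:rate}
|U_{y,r}-Y^y|\le Cr^\beta\quad\text{in }B_3,\qquad\text{for some }\beta>0.
\end{equation}

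\noindent\emph{Step 2. $T$ is a manifold.} The zero set of $Y^y$ is made of three half-hyperplanes with a common axis $A_y$, and $|Y^y|\ge c\dist(\cdot,\{Y^y=0\})^{3/2}$. Let $y,y'\in T$ and $r=|y-y'|$. The maps $U_{y,r}$ and $U_{y',r}$ differ by the translation $(y'-y)/r$ and by a factor bounded above and below. By \eqref{eq:rate}, the zero set of $Y^y$ and the translated zero set of $Y^{y'}$ are $Cr^\alpha$--close in $B_2$, with $\alpha=2\beta/3$. So the axes and the walls depend H\"older continuously on $y$, and
\[
\dist(y'-y,A_y)\le C|y'-y|^{1+\alpha}.
\]
Hence, near $x_0$, the set $T$ is a graph over a subset of $A_{x_0}$, with H\"older continuous tangent spaces $A_y$.

This subset contains a neighborhood of the origin. To see it, fix a small $r$ and $a\in A_{x_0}\cap B_{1/2}$. In the plane $a+A_{x_0}^\perp$ take the equilateral triangle whose vertices lie on the bisectors of the three sectors, at distance one from $a$. The closed sets $C_i=\supp U^i_{x_0,r}$ cover the triangle, and the $i$--th vertex lies in $C_i$. By \eqref{eq:supp}, the side joining vertices $i$ and $j$ lies in $C_i\cup C_j$. The Knaster--Kuratowski--Mazurkiewicz lemma provides a point of $C_1\cap C_2\cap C_3$ in the triangle. So $T$ is a $C^{1,\alpha}$ manifold of dimension $N-2$.

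\medskip
\noindent\emph{Step 3. The three sheets.} Let $x\in\Gamma\setminus T$ be close to $x_0$. Let $y\in T$ be nearest to $x$, and put $r=|x-y|$. Then $x-y\perp A_y$. By Corollary \ref{cor:stab}, outside a thin neighborhood of $A_y$ the set $\Gamma(U_{y,r})\cap B_2$ consists of three regular graphs over the walls of $Y^y$. In particular $x\in\cR$, and so $\cS=T$ near $x_0$.

The three graphs are bounded in $C^{1,3/4}$, and by \eqref{eq:rate} their height is at most $Cr^\beta$. By interpolation, their $C^{1,3/8}$ norm is bounded by a positive power of $r$. With Step 2, this shows that the tangent planes of the three sheets extend H\"older continuously to $T$, where they contain the walls of $Y^y$.
\end{proof}

This also completes the proof of Theorem \ref{thm:loc}.

\section{Back to the partition problem. Proof of the main results}\label{sec:end}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:sing}]
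Let $U$ be given by Theorem \ref{thm:ext}, and apply Theorem \ref{thm:loc}. For $j\ne i$ the group $U^j$ vanishes a.e.\ on $\omega_i$. Since $|\omega_i|>0$ and $|\{U=0\}|=0$, we have $n_i\ge1$ for every $i$.

As $U^i\in H^1_0(\omega_i)$, the inclusion $\{U^i\ne0\}\subset\omega_i$ holds q.e. It follows that $|O_i\setminus\omega_i|=0$, so $O_i\subset\tw_i$. Conversely, if a ball is contained in $\omega_i$ up to a null set, then all the other groups vanish on it. Hence $\tw_i=O_i$.

We now show that $\omega_i\subset O_i$ q.e. Take $f\in H^1_0(\Omega)$ with $\omega_i=\{f>0\}$ q.e. Each $x\in\Omega\setminus O_i$ lies in $\supp U^j$ for some $j\ne i$. By Lemma \ref{lem:clean}, the set $\{U^j\ne0\}$ has positive lower density at $x$, and $f=0$ a.e.\ on this set. Quasi-every point is a Lebesgue point of $f$, so $f=0$ q.e.\ on $\Omega\setminus O_i$.

In particular $U^i\in H^1_0(O_i)$, and its components are eigenfunctions of $O_i$. All the other statements are contained in Theorem \ref{thm:loc}.
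\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:F}]
Let $\omega^n\in\cQ_m(\Omega)$ with $\bl(\omega^n)\to\xi$. The first $k_i$ orthonormal eigenfunctions of the cells converge weakly, along a subsequence, to the components of some $v\in H^1_0(\Omega;X)$. These components are still orthonormal. By the min--max principle, the cells $\{v^i\ne0\}$ form a partition $\omega$ with $\bl(\omega)\le\xi$ in each coordinate.

Given any $\omega'\in\cQ_m(\Omega)$, we can therefore minimize the sum of the coordinates of $\bl(\omega)$ under the constraint $\bl(\omega)\le\bl(\omega')$. A minimizer $\omega$ is efficient, and by Theorem \ref{thm:main} we have $\bl(\tw)\le\bl(\omega)\le\bl(\omega')$. So every quasi-open partition is dominated by an analytically regular one, and the infima over $\cP_m(\Omega)$ and $\cQ_m(\Omega)$ coincide. Part (a) follows. So does (b), since the compactness just proved gives a minimizer in $\cQ_m(\Omega)$.

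In case (c), minimality forces $\lambda_j(\tw_i)=\lambda_j(\omega_i)$ for $j\le k_i$. Since $H^1_0(\omega_i)\subset H^1_0(\tw_i)$, the first $k_i$ eigenfunctions of $\omega_i$ are also first $k_i$ eigenfunctions of $\tw_i$. Let $G$ be a connected component of $\tw_i$. As $U^i\not\equiv0$ on $G$, we have $\lambda_1(G)\le\lambda_{k_i}(\omega_i)$. If the inequality is strict, the ground state of $G$ lies in the span of those eigenfunctions. If not, some component of $U^i$ is a nonzero multiple of the ground state on $G$. In both cases a function in $H^1_0(\omega_i)$ has no zeros in $G$, so $G\subset\omega_i$ q.e.
\end{proof}

\appendix

\section{Counting points by entropy}

The next lemma plays the role of the discrete Reifenberg theorem of \cite{NV}. Its proof uses the two identities behind the concavity of the entropy power; see \cite{Vi}. For a different recent use of entropy along the heat flow in geometric measure theory, see \cite{DGPR}.

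\begin{lemma}\label{lem:entropy}
Let $1\le h\le N$, $M\ge1$ and $0<\delta\le1$. Let $S\subset B_1$ be a set whose points are at mutual distance at least $\delta$. For each $y\in S$ let $P_y:(0,3]\to[0,M]$ be a Borel function with $\int_0^3P_y(R)\,dR/R\le M$. Assume that for all $x\in S$ and $r\in(0,1]$ there is an affine subspace $L_{x,r}$ of dimension $N-h$ such that
\[
\dist(y,L_{x,r})^2\le M(R/r)^Mr^2P_y(R)\qquad\text{for }y\in S,\quad|y-x|+r\le R\le3.
\]
Then $\#S\le C(N,M)\,\delta^{h-N}$.
\end{lemma}

\begin{proof}
Let $Y$ be uniformly distributed on $S$, and let $G$ be an independent standard Gaussian vector. The density $p_t$ of $Z_t=Y+\sqrt t\,G$ is a finite sum of Gaussians and solves $\partial_tp=\frac12\Delta p$. Put
\[
\mathcal E(t)=-\int p\log p,\qquad\mathcal I(t)=\int p|\nabla\log p|^2=-\int p\,\Delta\log p.
\]
Integration by parts gives the classical identities
\[
\mathcal E'=\tfrac12\mathcal I,\qquad\mathcal I'=-\int p\,|\nabla^2\log p|^2.
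\]
Direct differentiation shows that
\[
t\nabla^2\log p_t(z)=\Sigma-I,\qquad\text{where }\Sigma=t^{-1}\operatorname{Cov}(Y\mid Z_t=z)\ge0.
\]
So $j=t\mathcal I=N-\E\tr\Sigma$ takes values in $[0,N]$, and $j=tj'+\E|I-\Sigma|^2$. Let $\sigma$ be the sum of the $h$ smallest eigenvalues of $\Sigma$. Since $(1-s)^2\ge1-2s$, we obtain
\begin{equation}\label{eq:j}
j\ge tj'+h-2\,\E\sigma.
\end{equation}

Let $r=\sqrt t\le1$, and let $x\in S$ be a point nearest to $Z_t$, chosen as a function of $Z_t$. Then $|Y-x|\le\min\{2r|G|,2\}$. The subspace $L_{x,r}$ depends only on $Z_t$, so
\[
\sigma\le r^{-2}\,\E\big[\dist(Y,L_{x,r})^2\mid Z_t\big].
\]
We apply the hypothesis with $R=\min\{r(1+2|G|),3\}$ and get $\E\sigma\le M\,\E[(1+2|G|)^MP_Y(R)]$. For fixed $Y$ and $G$ we have $\int_0^1P_Y(R)\,dr/r\le M+M\log(1+2|G|)$. Hence $\int_0^1\E\sigma\,dt/t\le C(N,M)$. Integrating \eqref{eq:j} against $dt/t$ yields
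\[
\mathcal E(1)-\mathcal E(\delta^2)=\frac12\int_{\delta^2}^1j\,\frac{dt}t\ge h\log\frac1\delta-C.
\]
Now $\mathcal E(1)\le C(N)$, because $Z_1$ has bounded second moment. The separation of the points gives $p_{\delta^2}\le C\delta^{-N}/\#S$, and therefore $\mathcal E(\delta^2)\ge\log\#S+N\log\delta-C$. We conclude that $\log\#S\le(N-h)\log(1/\delta)+C$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Al} O. Alper, On the singular set of free interface in an optimal partition problem, Comm. Pure Appl. Math. 73 (2020).

\bibitem{AT} J. Azzam, X. Tolsa, Characterization of $n$-rectifiability in terms of Jones' square function: Part II, Geom. Funct. Anal. 25 (2015).

\bibitem{BH} M. Bridson, A. Haefliger, \emph{Metric Spaces of Non-Positive Curvature}, Springer, 1999.

\bibitem{BBH} D. Bucur, G. Buttazzo, A. Henrot, Existence results for some optimal partition problems, Adv. Math. Sci. Appl. 8 (1998).

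\bibitem{CKL} L. Caffarelli, A. Karakhanyan, F.-H. Lin, The geometry of solutions to a segregation problem for nondivergence systems, J. Fixed Point Theory Appl. 5 (2009).

\bibitem{CL1} L. Caffarelli, F.-H. Lin, An optimal partition problem for eigenvalues, J. Sci. Comput. 31 (2007).

\bibitem{CL2} L. Caffarelli, F.-H. Lin, Singularly perturbed elliptic systems and multi-valued harmonic functions with free boundaries, J. Amer. Math. Soc. 21 (2008).

\bibitem{CTV} M. Conti, S. Terracini, G. Verzini, On a class of optimal partition problems related to the Fu\v{c}\'{\i}k spectrum and to the monotonicity formulae, Calc. Var. Partial Differential Equations 22 (2005).

\bibitem{De} B. Dees, Rectifiability of the singular set of harmonic maps into buildings, J. Geom. Anal. 32 (2022).

\bibitem{DMSV} C. De Lellis, A. Marchese, E. Spadaro, D. Valtorta, Rectifiability and upper Minkowski bounds for singularities of harmonic $Q$-valued maps, Comment. Math. Helv. 93 (2018).

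\bibitem{DGPR} G. De Philippis, L. Gennaioli, A. Pigati, F. Rindler, Scale-invariant bounds on thin sets for measures satisfying a first-order PDE and the anisotropic Michael--Simon inequality, arXiv:2609.34573.

\bibitem{DSS1} D. De Silva, O. Savin, H. Shahgholian, Triple junctions in multi-phase obstacle type problems, arXiv:2610.18270.

\bibitem{DSS2} D. De Silva, O. Savin, H. Shahgholian, Regularity of $T$-junctions in the optimal partition problem, arXiv:2612.13914.

\bibitem{EI} A. El Soufi, S. Ilias, Laplacian eigenvalue functionals and metric deformations on compact manifolds, J. Geom. Phys. 58 (2008).

\bibitem{GS} M. Gromov, R. Schoen, Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one, Publ. Math. IH\'ES 76 (1992).

\bibitem{HHT1} B. Helffer, T. Hoffmann-Ostenhof, S. Terracini, Nodal domains and spectral minimal partitions, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009).

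\bibitem{HHT2} B. Helffer, T. Hoffmann-Ostenhof, S. Terracini, On spectral minimal partitions: the case of the sphere, in \emph{Around the Research of Vladimir Maz'ya III}, Springer, 2010.

\bibitem{KNS} D. Kinderlehrer, L. Nirenberg, J. Spruck, Regularity in elliptic free boundary problems I, J. Analyse Math. 34 (1978).

\bibitem{KS} N. Korevaar, R. Schoen, Sobolev spaces and harmonic maps for metric space targets, Comm. Anal. Geom. 1 (1993).

\bibitem{KL} D. Kriventsov, F.-H. Lin, Regularity for shape optimizers: the degenerate case, Comm. Pure Appl. Math. 72 (2019).

\bibitem{Mo} C. B. Morrey, \emph{Multiple Integrals in the Calculus of Variations}, Springer, 1966, Chapter 6.

\bibitem{NV} A. Naber, D. Valtorta, Rectifiable-Reifenberg and the regularity of stationary and minimizing harmonic maps, Ann. of Math. 185 (2017).

\bibitem{Ne} T. Negishi, Welfare economics and existence of an equilibrium for a competitive economy, Metroeconomica 12 (1960).

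\bibitem{OV} R. Ognibene, B. Velichkov, Structure of the free interfaces near triple junction singularities in harmonic maps and optimal partition problems, Arch. Ration. Mech. Anal. (2026); arXiv:2412.00781.

\bibitem{RTT} M. Ramos, H. Tavares, S. Terracini, Extremality conditions and regularity of solutions to optimal partition problems involving Laplacian eigenvalues, Arch. Ration. Mech. Anal. 220 (2016); arXiv:1403.6313.

\bibitem{STTZ} N. Soave, H. Tavares, S. Terracini, A. Zilio, H\"older bounds and regularity of emerging free boundaries for strongly competing Schr\"odinger equations with nontrivial grouping, Nonlinear Anal. 138 (2016).

\bibitem{ST} N. Soave, S. Terracini, Liouville theorems and 1-dimensional symmetry for solutions of an elliptic system modelling phase separation, Adv. Math. 279 (2015).

\bibitem{SS} I. Stoner, Y. Sun, Rectifiability of the singular strata for harmonic maps to DM-complexes, arXiv:2609.00183.

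\bibitem{Su} M. Sundqvist, The Y-partition is the optimal three-partition for the disc and the harmonic oscillator, arXiv:2609.21964.

\bibitem{TT} H. Tavares, S. Terracini, Regularity of the nodal set of segregated critical configurations under a weak reflection law, Calc. Var. Partial Differential Equations 45 (2012).

\bibitem{TZ} H. Tavares, A. Zilio, Regularity of all minimizers of a class of spectral partition problems, Math. Eng. 3 (2021); arXiv:2002.04064.

\bibitem{Vi} C. Villani, A short proof of the ``concavity of entropy power'', IEEE Trans. Inform. Theory 46 (2000).

\end{thebibliography}

\end{document}
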